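\documentclass[10pt]{amsart}
\usepackage{algorithm,algorithmic,amsmath,amssymb,amsfonts,hyperref}

\title[Semidefinite programming in time quasi-linear in the precision]{On solving semidefinite programs in time quasi-linear in the precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tp}{\mathsf{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
The ellipsoid method and the interior point method both solve well-bounded semidefinite programs in polynomial time on a Turing machine, but the known bounds grow at least quadratically with the required number of digits. We give a deterministic interior point method whose bit complexity is linear in this number and in the input length, up to logarithmic factors and an explicit polynomial in the dimensions. It needs no starting point and returns exactly feasible primal and dual solutions. The proof rescales and rounds the problem data recursively, in the manner of fast algorithms for the greatest common divisor.
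\end{abstract}

\maketitle

\section{Introduction}

An algorithm that calls a semidefinite programming (SDP) solver has a rigorous running time only if the cost of the solver is known in bit operations. In this paper we study that cost for the problem
\begin{equation}\label{eq:sdp}
\begin{gathered}
\val=\inf\{\langle C,X\rangle : X\in\cF\},\\
\cF=\{X\in\cS^n : X\succeq 0,\ \langle A_j,X\rangle=b_j \text{ for } j=1,\dots,m\}.
\end{gathered}
\end{equation}
Here $\cS^n$ is the space of real symmetric $n\times n$ matrices and $\langle X,Y\rangle=\Tr(XY)$. As usual, $A_1,\dots,A_m$ are assumed to be linearly independent. We write $L$ for the orthogonal complement of their span, and we take the accuracy $\epsilon$ to be a power of $1/2$.

The basic result is due to Gr\"otschel, Lov\'asz and Schrijver, who used the ellipsoid method. De Klerk and Vallentin obtained it with an interior point method.

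\begin{theorem}[\cite{GLS,dKV}]\label{th:old}
Let the data of \eqref{eq:sdp} be rational. Suppose that a rational $X_0\in\cF$ and rationals $0<r\le R$ are given, with
\[
X_0+\{Y\in L:\|Y\|_F\le r\}\subseteq\cF\subseteq X_0+\{Y\in L:\|Y\|_F\le R\}.
\]
Let $\sigma$ be the total bit size of $X_0,C,A_1,\dots,A_m,b$. Then a rational $X^*\in\cF$ with $\langle C,X^*\rangle-\val\le\epsilon$ can be computed in time polynomial in $\sigma$, $\log(R/r)$ and $\log(1/\epsilon)$.
\end{theorem}

In both proofs the number of iterations is proportional to $\log(1/\epsilon)$, and so is the length of the numbers handled in an iteration. The resulting bounds are therefore at least quadratic in $\log(1/\epsilon)$. As far as we know, the same is true of every earlier bit complexity bound for \eqref{eq:sdp} that is polynomial in $n$ and $m$. We will remove one of these two factors.

Fix a rational $\omega\in(2,5/2]$ that is larger than the exponent of matrix multiplication, and put
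\[
W=\sqrt n\,\bigl(mn^2+m^\omega+n^\omega\bigr)+m^{\omega-1}n^2 .
\]
One may take $\omega=2.38$ by \cite{CW}, and any $\omega>9/4$ by \cite{OAI,Pass}. If $\omega\le 7/3$, the last term of $W$ can be dropped, as one sees by treating $m\le n^{3/2}$ and $m>n^{3/2}$ separately. We write $\tO(F)$ for $F\cdot(\log (2nF))^{O(1)}$. This notation may hide powers of $\log\log(1/\epsilon)$, but it never hides a power of $\log(1/\epsilon)$.

\begin{theorem}\label{th:main}
Let the data of \eqref{eq:sdp} be integral, and let $\ell\ge\max\{1,\log_2(1/\epsilon)\}$ be such that
\begin{enumerate}
\item[(i)] $\|C\|_F\le 2^\ell$, $\|b\|\le 2^\ell$, and $2^{-\ell}\|y\|\le\|\sum_j y_jA_j\|_F\le 2^\ell\|y\|$ for all $y\in\R^m$;
\item[(ii)] some $X_0\in\cF$ satisfies $X_0\succeq 2^{-\ell}I$, and every $X\in\cF$ satisfies $\Tr X\le 2^\ell$.
\end{enumerate}
There is a deterministic algorithm which, given only the data and $\epsilon$, uses $\tO(W\ell)$ bit operations and returns rational $X^*$ and $y^*$ with
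\[
X^*\in\cF,\qquad C-\sum_{j=1}^m y^*_jA_j\succeq0,\qquad \langle C,X^*\rangle-b^\tp y^*\le\epsilon .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Under the assumptions of Theorem~\ref{th:old}, a matrix $X^*$ as in that theorem can be computed deterministically with
\[
\tO\bigl(W\cdot(\sigma+\log(R/r)+\log(1/\epsilon))\bigr)
\]
bit operations.
\end{corollary}

The dependence on $\epsilon$ is optimal up to powers of $\log\log(1/\epsilon)$. Indeed, the minimum of $2X_{12}$ over $2\times 2$ matrices $X\succeq 0$ with $X_{11}=1$ and $X_{22}=2$ is $-2\sqrt2$. Since $|p/q-\sqrt2|\ge 1/(4q^2)$ for all integers $p$ and $q\ge1$, a rational $\epsilon$-optimal solution has $\Omega(\log(1/\epsilon))$ bits.

The proof rests on the following observation. Once the problem has been rescaled around a point near the central path, the leading $O(k+\log n)$ bits of its data suffice to reduce the duality gap by a further factor $2^k$. They also suffice to find the next rescaling. This holds however small the gap already is, and it requires neither nondegeneracy nor strict complementarity. We can therefore gain $k$ bits by two recursive calls that gain $k/2$ bits each, on truncated data. All Newton steps then take place in precision polylogarithmic in $n$.

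This pattern of recursion comes from the gcd algorithms of Lehmer, Knuth and Sch\"onhage \cite{Lehmer,Knuth,Schoenhage}. Novocin, Stehl\'e and Villard \cite{NSV} used it for lattice reduction. Rescaling the current iterate to the identity goes back to Karmarkar \cite{Karmarkar}.

There is a large literature on the dependence on $n$ and $m$. Jiang, Kathuria, Lee, Padmanabhan and Song \cite{JKLPS} find nearly feasible, nearly optimal solutions with about $\sqrt n(mn^2+m^\omega+n^\omega)\log(1/\epsilon)$ operations on real numbers. For $\omega\le7/3$, Theorem~\ref{th:main} attains a bound of this form in \emph{bit} operations, and we use their low-rank updates to do so. Smaller exponents in the dimensions are known when $m$ is close to $n^2$ \cite{HJSTZ}, and, with randomization, when $m$ is much smaller than $n$ \cite{SZ}. We do not improve on those exponents. The bounds in these two papers are stated up to unspecified powers of $\log(1/\epsilon)$.

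We close this introduction with earlier work on precision. Ghadiri, Peng and Vempala \cite{GPV} analyze the bit complexity of fast interior point methods for linear programming, and their bounds are quadratic in $\log(1/\epsilon)$. Strongly polynomial algorithms for linear programming have since been announced (see \cite{LTF} and its references), but they do not cover SDP. Iterative refinement, developed for linear programs in \cite{GS} and for SDP in \cite{MAST}, also solves a sequence of rescaled problems to low accuracy. It updates the full-length solution after every call, and those papers do not give a quasi-linear bit complexity. Superlinearly convergent methods such as \cite{MST} need only $O(\log\log(1/\epsilon))$ final iterations, but this is under a regularity assumption and beyond a threshold that depends on the instance.

\section{Preliminaries}

\subsection{Notation}

\begin{itemize}
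\item The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the operator norm of a matrix or linear map. The space $\cS^n$ carries the Frobenius norm $\|\cdot\|_F$.
\item We put $AX=(\langle A_j,X\rangle)_{j=1}^m$, so that $A^*y=\sum_j y_jA_j$.
\item A \emph{$p$-bit number} is an integer multiple of $2^{-p}$ of absolute value at most $2^p$. To \emph{round to $p$ places} is to replace each entry by a nearest multiple of $2^{-p}$. Symmetric matrices are rounded symmetrically.
\item A \emph{normalizer} of a matrix $M\succ0$ is a real square matrix $T$ with $T^\tp MT=I$. It satisfies $TT^\tp=M^{-1}$ and $T^{-1}=T^\tp M$.
\item We put $W_0=mn^\omega+m^{\omega-1}n^2$. Since $\omega\le5/2$, we have $W_0\le W$.
\end{itemize}

\subsection{Quasi-linear time operations}

Products, quotients, square roots and gcds of $p$-bit integers cost $\tO(p)$ bit operations \cite{BZ}. A fast matrix multiplication algorithm has logarithmic recursion depth, so a product of two $d\times d$ matrices with $p$-bit entries can be computed exactly at cost $\tO(d^\omega p)$. Rectangular products are cut into square ones. We need two more tools.

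\begin{theorem}[Birmpilis, Labahn, Storjohann \cite{BLS}]\label{th:solve}
Let $M$ be a nonsingular integer $d\times d$ matrix and $v$ an integer vector, both with $p$-bit entries. Then the rational vector $M^{-1}v$ can be computed exactly and deterministically with $\tO(d^\omega p)$ bit operations.
\end{theorem}

The second tool is standard block elimination; compare \cite{DDH}. We include a proof because we need the cost to be quasi-linear in $p$.

\begin{lemma}\label{lem:normalizer}
Let $M\in\cS^d$ satisfy $2^{-p}I\preceq M\preceq 2^pI$, where $p\ge\log_2(2d)$. Given $M$ to $O(p)$ places, one can compute with $\tO(d^\omega p)$ bit operations a matrix with $O(p)$-bit entries that lies within distance $2^{-p}$ of a normalizer of $M$. Consequently $M^{-1}$ can be approximated to within $2^{-p}$ at the same cost.
\end{lemma}

\begin{proof}
For $q\ge1$ consider the task of finding $T$ with $\|T^\tp MT-I\|\le2^{-q}$. Any such $T$ has $\|T\|\le2^p$, and so it lies within $2^{p-q}$ of the normalizer $T(T^\tp MT)^{-1/2}$. Hence $q=O(p)$ suffices. The bound on $\|T\|$ also shows that $M$ and $T$ may be rounded to $q+O(p)$ places, at the price of increasing $p$ and $q$ by a constant.

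For $d=1$ we take a square root and divide. For $d>1$, split $M$ into $2\times2$ blocks of nearly equal size, and let $q'=q+c_0p$ with a large constant $c_0$. Solve the task for $M_{11}$ and $q'$, obtaining $T_1$. Then $\|T_1T_1^\tp-M_{11}^{-1}\|\le2^{p-q'}$. Put
\[
E=\begin{pmatrix}I&-T_1T_1^\tp M_{12}\\0&I\end{pmatrix},\qquad
E^\tp ME=\begin{pmatrix}M_{11}&F\\F^\tp&M'\end{pmatrix}.
\]
Here $\|F\|\le2^{3p-q'}$. The block $M'$ lies within $2^{5p-2q'}$ of the Schur complement $M_{22}-M_{21}M_{11}^{-1}M_{12}$, whose spectrum is contained in $[2^{-p},2^p]$. Solve the task for $M'$ and $q'$, with $p+1$ in place of $p$, obtaining $T_2$. Then $T=E\diag(T_1,T_2)$ has error at most $2^{-q'}+2^{5p+1-q'}\le 2^{-q}$.

The recursion has depth $\lceil\log_2 d\rceil$, so all numbers have $O(p\log(2d))$ bits. Each call makes two calls of half the size and $O(1)$ matrix products, which gives the stated cost.
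\end{proof}

\subsection{Instances, transformations and the barrier function}

From here to the end of Section~\ref{sec:rounding} we work with linear matrix inequalities, and we assume $n\ge2$ and $1\le m\le n^2$. An \emph{instance} is a tuple $P=(B_0,B_1,\dots,B_m;c)$ with $B_j\in\cS^n$ and $c\in\R^m$. It stands for the problem
\[
\min\{c^\tp y: S(y)\succeq0\},\qquad S(y)=B_0+\cB y,\qquad \cB y=\sum_{j=1}^m y_jB_j .
\]

\begin{definition}
The \emph{defect} of an instance $P$ is
\[
\df(P)=\max\bigl\{\|B_0-I\|_F,\ \|\cB^*\cB-I\|,\ \|c-\cB^*I\|\bigr\}.
\]
A \emph{transformation} is a tuple $g=(\eta,u,T,G)$ with $\eta\ge1$, $u\in\R^m$, $T\in\R^{m\times m}$ and $G\in\R^{n\times n}$. We call $\eta$ its \emph{gain}. The instance $Pg$ is given by
\[
B_0'=G^\tp S(u)G,\qquad \cB'z=G^\tp(\cB Tz)G,\qquad c'=\eta T^\tp c .
\]
\end{definition}

One has $(Pg_1)g_2=P(g_1g_2)$, where
\[
g_1g_2=(\eta_1\eta_2,\ u_1+T_1u_2,\ T_1T_2,\ G_1G_2).
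\]
If all entries have $p$ bits, then $Pg$ and $g_1g_2$ can be computed exactly at cost $\tO(W_0p)$. The dominant operations are $O(m)$ products of $n\times n$ matrices and one product of an $n^2\times m$ matrix with an $m\times m$ matrix.

For $\Sigma\in\cS^n$ let $\cH(\Sigma)$ be the $m\times m$ matrix with entries $\Tr(\Sigma B_i\Sigma B_j)$. We have $z^\tp\cH(\Sigma)z=\Tr(\Sigma Y\Sigma Y)$ with $Y=\cB z$. Replacing the two factors $\Sigma$ one at a time shows that
\begin{equation}\label{eq:mono}
0\preceq\Sigma\preceq\Sigma'\quad\Longrightarrow\quad\cH(\Sigma)\preceq\cH(\Sigma').
\end{equation}
Let $\cB$ be injective. On $\{y:S(y)\succ0\}$ the barrier function $f_\eta(y)=\eta c^\tp y-\ln\det S(y)$ has gradient $\eta c-\cB^*(S(y)^{-1})$ and Hessian $H(y)=\cH(S(y)^{-1})\succ0$. The local norm, the Newton step and the Newton decrement are
\[
\|d\|_y=(d^\tp H(y)d)^{1/2},\qquad v_\eta(y)=-H(y)^{-1}\nabla f_\eta(y),\qquad \lambda_\eta(y)=\|v_\eta(y)\|_y .
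\]
Part (a) of the next lemma links the decrement to the defect. The other parts are versions of standard estimates; see \cite[Chapter 2]{Renegar}.

\begin{lemma}\label{lem:newton}
Let $\cB$ be injective, $S(y)\succ0$ and $\eta\ge1$.
\begin{enumerate}
\item[(a)] If $T$ and $G$ are normalizers of $H(y)$ and $S(y)$ respectively, and $g=(\eta,y,T,G)$, then $\df(Pg)=\lambda_\eta(y)$.
\item[(b)] If $\alpha\ge1$, then $\lambda_{\alpha\eta}(y)\le\alpha\lambda_\eta(y)+(\alpha-1)\sqrt n$.
\item[(c)] If $s=\|d\|_y<1$, then $S(y+d)\succ0$ and
\[
\lambda_\eta(y+d)\le(1+s)\Bigl(\|d-v_\eta(y)\|_y+\frac{s^2}{1-s}\Bigr).
\]
\item[(d)] If $\df(P)\le1/64$, then $\lambda_1(0)\le1/20$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $GG^\tp=S(y)^{-1}$, the instance $Pg$ has $B_0'=I$, $\cB'^*\cB'=T^\tp H(y)T=I$ and $c'-\cB'^*I=T^\tp\nabla f_\eta(y)$. The last vector has norm $\lambda_\eta(y)$.

With the same $T$ and $G$, the transformation $(1,y,T,G)$ changes $f_\eta$ only by an affine substitution and an additive constant. In (b) and (c) we may thus assume that $y=0$, $B_0=I$ and $\cB^*\cB=I$.

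(b) Write $\alpha\eta c-\cB^*I=\alpha(\eta c-\cB^*I)+(\alpha-1)\cB^*I$, and use $\|\cB^*I\|\le\sqrt n$.

(c) The matrix $D=\cB d$ has $\|D\|_F=s$, so $I+D\succ0$. From $(I+D)^{-1}=I-D+D^2(I+D)^{-1}$ we get
\[
\nabla f_\eta(d)=d-v_\eta(0)-\cB^*\bigl(D^2(I+D)^{-1}\bigr).
\]
The last term has norm at most $s^2/(1-s)$, and $H(d)\succeq(1+s)^{-2}I$ by \eqref{eq:mono}.

(d) We have $\|\nabla f_1(0)\|\le\frac1{64}+(\frac{65}{64})^{1/2}\frac1{63}\le\frac1{30}$ and $H(0)\succeq(\frac{64}{65})^2\frac{63}{64}I\succeq0.95I$.
\end{proof}

\section{An upper bound on the norm of a transformation}

We now show that a transformation between two instances of small defect is bounded in terms of $n$ and its gain alone. The argument uses the orthogonality of primal and dual displacements, which is the usual way to compare two points of a central path; see e.g.\ \cite{VY}.

For an instance with $\df(P)\le1/4$ put
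\[
Z(P)=I+\cB(\cB^*\cB)^{-1}(c-\cB^*I).
\]
The singular values of $\cB$ lie in $[\sqrt{3/4},\sqrt{5/4}]$, and the eigenvalues of $B_0$ lie in $[3/4,5/4]$. Hence
\begin{equation}\label{eq:Z}
\cB^*Z(P)=c,\qquad \tfrac12I\preceq Z(P)\preceq\tfrac32I,\qquad\langle B_0,Z(P)\rangle\le2n .
\end{equation}

\begin{lemma}\label{lem:bound}
Let $g=(\eta,u,T,G)$, and suppose that $P$ and $Pg$ have defect at most $1/4$. Then $S=S(u)$ and $Z=\eta^{-1}GZ(Pg)G^\tp$ satisfy
\begin{equation}\label{eq:pair}
S\succ0,\qquad Z\succ0,\qquad \cB^*Z=c,\qquad\langle S,Z\rangle\le2n/\eta .
\end{equation}
Moreover,
\[
\Tr S\le8n,\qquad\|u\|\le11n,\qquad\|T\|\le14n,\qquad\|G\|^2\le11n\eta .
\]
\end{lemma}

\begin{proof}
Primes refer to $Pg$. Since $G^\tp SG=B_0'\succ0$, the matrix $G$ is invertible, and $S,Z\succ0$. Since $\cB'$ is injective, $T$ is invertible. Now \eqref{eq:Z} for $Pg$ gives $\eta T^\tp\cB^*Z=\eta T^\tp c$ and $\eta\langle S,Z\rangle\le2n$. This proves \eqref{eq:pair}.

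Next, $\langle S-B_0,Z-Z(P)\rangle=u^\tp(\cB^*Z-\cB^*Z(P))=0$. Therefore
\[
\tfrac12\Tr S+\tfrac34\Tr Z\le\langle S,Z(P)\rangle+\langle B_0,Z\rangle=\langle S,Z\rangle+\langle B_0,Z(P)\rangle\le4n .
\]
It follows that $\Tr S\le8n$ and $\|G\|^2\le\Tr(GG^\tp)\le2\eta\Tr Z\le11n\eta$. From $\cB u=S-B_0$ we get $\|u\|\le\sqrt{4/3}\,(8n+\frac54n)\le11n$.

Finally, $S=G^{-\tp}B_0'G^{-1}\succeq\frac34G^{-\tp}G^{-1}$ gives $\|G^{-1}\|^2\le\frac{32}3n$. Since $\cB Tz=G^{-\tp}(\cB'z)G^{-1}$, we conclude that $\|T\|\le\sqrt{4/3}\cdot\frac{32}3n\cdot\sqrt{5/4}\le14n$.
\end{proof}

As a consequence, only the leading bits of $P$ and $g$ matter. For the rest of the paper let
\[
\delta=2^{-8},\qquad p(k)=4k+9\lceil\log_2n\rceil+22 .
\]

\begin{lemma}\label{lem:perturb}
Let $k\ge1$ and $\df(P)\le1/4$. Let the instance $\hat P$ differ from $P$ by at most $2^{-p(k)}$ in each entry.
\begin{enumerate}
\item[(a)] We have $\df(\hat P)\le\df(P)+\delta2^{-k}$.
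\item[(b)] Let $g$ and $\hat g$ have gain $2^k$ and differ by at most $2^{-p(k)}$ in each entry. If $\df(Pg)\le1/4$, then $\df(\hat P\hat g)\le\df(Pg)+\delta2^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any instance of defect at most $1/4$ and change each entry by at most $\zeta\le1/(2n^2)$. Then $B_0$ changes by at most $n\zeta$, and $\cB$ by at most $\sqrt m\,n\zeta\le n^2\zeta$. So $\cB^*\cB$ changes by at most $(2\sqrt{5/4}+\frac12)n^2\zeta$. The vector $c-\cB^*I$ changes by at most $\sqrt m(1+n)\zeta$. Thus the defect changes by at most $3n^2\zeta$, which proves (a).

For (b), note that the entries of $P$ are at most $2n$ in absolute value. By Lemma~\ref{lem:bound}, all entries of $P,\hat P,g,\hat g$ are then bounded by $\Gamma=8n2^k$. An entry of $Pg$ is a sum of at most $(m+1)n^2\le2n^4$ products, each of at most four entries of $P$ and $g$. So $Pg$ and $\hat P\hat g$ differ entrywise by at most
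\[
\zeta=2n^4\cdot4\Gamma^3\,2^{-p(k)}=2^{12}n^72^{3k-p(k)} .
\]
By the choice of $p(k)$ we have $3n^2\zeta\le\delta2^{-k}$.
\end{proof}

\section{The short-step algorithm in low precision}\label{sec:short}

The base case of our recursion is a transformation of gain $2$.

\begin{definition}
A \emph{doubling routine} takes an instance $P$ with $O(\log n)$-bit entries and $\df(P)\le1/64$. It returns a transformation of gain $2$ with $O(\log n)$-bit entries. This must differ by at most $2^{-p(1)}$ in each entry from some real transformation $g^\circ$ of gain $2$ with $\df(Pg^\circ)\le\delta/2$.
\end{definition}

\subsection{Following the central path}

Let $N$ be the least power of two with $N\ge32\sqrt n$, and let $\eta_t=\min\{1+t/N,\,2\}$.

\begin{algorithm}
\caption{Short-step doubling routine}\label{alg:double}
\begin{algorithmic}
\REQUIRE an instance $P$ with $\df(P)\le1/64$
\STATE $y_0\leftarrow0$
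\FOR{$t=0,\dots,N+1$}
\STATE find $d_t$ with $\|d_t-v_{\eta_t}(y_t)\|_{y_t}\le10^{-2}$ if $t<N$, and $\le10^{-4}$ if $t\ge N$
\STATE $y_{t+1}\leftarrow y_t+d_t$
\ENDFOR
\STATE compute $T$ and $G$ within $2^{-p(1)}$ of normalizers of $H(y_{N+2})$ and $S(y_{N+2})$
\STATE return $(2,y_{N+2},T,G)$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:path}
In Algorithm~\ref{alg:double} we have $\lambda_{\eta_t}(y_t)\le1/20$ and $\|d_t\|_{y_t}\le0.06$ throughout, and $\lambda_2(y_{N+2})\le\delta/2$. Moreover, $\|y_t\|\le11n$, and $S_t=S(y_t)$ satisfies
\begin{equation}\label{eq:cond}
\frac1{22n}I\preceq S_t\preceq8nI .
\end{equation}
\end{lemma}

\begin{proof}
We apply the parts of Lemma~\ref{lem:newton}. By (d), $\lambda_{\eta_0}(y_0)\le1/20$. Suppose that $t<N$ and $\lambda_{\eta_t}(y_t)\le1/20$. Then $\|d_t\|_{y_t}\le0.06$, and (c) gives
\[
\lambda_{\eta_t}(y_{t+1})\le1.06\,(0.01+0.06^2/0.94)\le1/60 .
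\]
By (b), $\lambda_{\eta_{t+1}}(y_{t+1})\le\frac{33}{32}\cdot\frac1{60}+\frac1{32}\le\frac1{20}$. By (c) again, the last two steps reduce the decrement to at most $0.003$, and then to at most $0.0002\le\delta/2$.

By (a), Lemma~\ref{lem:bound} applies to $(\eta_t,y_t,T,G)$, where $T$ and $G$ are exact normalizers of $H(y_t)$ and $S_t$. Since $S_t^{-1}=GG^\tp$, this gives the remaining claims.
\end{proof}

By \eqref{eq:mono} and \eqref{eq:cond}, the eigenvalues of $H(y_t)$ lie between $n^{-O(1)}$ and $n^{O(1)}$. So $d_t$ and $y_t$ can be taken to have $O(\log n)$-bit entries. By Lemmas~\ref{lem:newton}(a) and~\ref{lem:path}, Algorithm~\ref{alg:double} is a doubling routine.

With Lemma~\ref{lem:normalizer}, forming and inverting the Hessian to accuracy $n^{-O(1)}$ costs $\tO(W_0)$. Doing this at every step gives a total of $\tO(\sqrt n\,W_0)$. That already suffices for a bound quasi-linear in the precision. The next subsection serves only to lower $\sqrt n\,W_0$ to $W$.

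\subsection{Maintaining the Hessian}\label{sec:hessian}

Following \cite{JKLPS}, we replace $S_t^{-1}$ in the Hessian by an approximation that changes by matrices of low rank. The updates follow a binary schedule, like the one used for linear programming in \cite{LV}. In place of the spectral decompositions of \cite{JKLPS} we use the following deterministic, finite precision procedure. Put
\[
\gamma=\frac1{100\log_2N},\qquad \err(\Sigma,S)=\|S^{1/2}\Sigma S^{1/2}-I\| .
\]

\begin{lemma}\label{lem:lowrank}
Let $S,\Sigma\in\cS^n$ have $O(\log n)$-bit entries, where $S$ satisfies \eqref{eq:cond} and $\|\Sigma\|\le44n$. Let $a\in[0,1/2]$ be a given multiple of $\gamma$. Suppose that at most $\rho\ge1$ eigenvalues of $S^{1/2}\Sigma S^{1/2}-I$ exceed $a$ in absolute value. Then with $\tO(n^\omega+n^2\rho)$ bit operations one can compute $n\times s$ matrices $U,V$ with $O(\log n)$-bit entries, where $s\le n$ and $s=\tO(\rho)$, such that
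\[
\err(\Sigma-UV^\tp-VU^\tp,S)\le a+3\gamma .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:normalizer} we obtain a normalizer $G$ of $S$, and hence $G^{-1}=G^\tp S$, to any prescribed accuracy $n^{-O(1)}$. The matrix $E^\circ=G^{-1}\Sigma G^{-\tp}-I$ has the same eigenvalues as $S^{1/2}\Sigma S^{1/2}-I$. Compute $E\in\cS^n$ with $O(\log n)$-bit entries and $\|E-E^\circ\|\le\gamma/2$.

Let $\theta=a+\gamma$, and let $q=O(\log^2n)$ be a power of two with $q\ge\gamma^{-1}\ln(4n)$. By repeated squaring compute exactly
\[
M=I+(E/\theta)^{2q}.
\]
Its entries have numerators and a common denominator of $\tO(1)$ bits. All but $\rho$ eigenvalues of $M$ are at most $1+(1-\gamma/2)^{2q}\le1+\frac1{4n}$. Hence $\log\det M=\tO(\rho)$.

Run symmetric Gaussian elimination on $M$, pivoting on a diagonal entry that is at least $2$ for as long as there is one. At the start and after each step, round the remaining matrix with entrywise error at most $n^{-3}$. Let $J$ be the set of pivot indices.

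Adding a matrix to the block that has not yet been eliminated adds the same matrix to the Schur complement, and leaves the earlier pivots unchanged. So at every stage we have performed exact elimination on a matrix $\tilde M$ with $\|\tilde M-M\|\le n\cdot n\cdot n^{-3}=1/n$. As $M\succeq I$, this gives
\[
(1-\tfrac1n)M\preceq\tilde M\preceq(1+\tfrac1n)M .
\]
In particular all stored entries have $\tO(1)$ bits. Schur complements of $M$ are $\succeq I$, and therefore
\[
2^{|J|}\le\det\tilde M_{JJ}\le e\det M_{JJ}\le e\det M .
\]
Thus $s=|J|=\tO(\rho)$, and the elimination costs $\tO(n^2\rho)$.

At termination the Schur complement of $\tilde M_{JJ}$ in $\tilde M$ has trace at most $2n$. Let $M_J$ consist of the columns of $M$ indexed by $J$. Schur complements are monotone and $M\preceq2\tilde M$, so the positive semidefinite matrix $M-M_JM_{JJ}^{-1}M_J^\tp$ has trace at most $4n$. A unit vector $v$ with $M_J^\tp v=0$ therefore has $v^\tp Mv\le4n$. By Jensen's inequality,
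\[
\|Ev\|\le(v^\tp E^{2q}v)^{1/(2q)}\le\theta(4n)^{1/(2q)}\le\theta e^{\gamma/2}\le a+2\gamma .
\]

Let $Q$ be $M_J$ times a normalizer of $M_J^\tp M_J=(M^2)_{JJ}\succeq I$. Then $\Pi=QQ^\tp$ is the orthogonal projection onto the column space of $M_J$. (If $J$ is empty, then $\Pi=0$.) With $Y=(I-\frac12\Pi)EQ$ we have
\[
E-QY^\tp-YQ^\tp=(I-\Pi)E(I-\Pi),
\]
and this matrix has norm at most $a+2\gamma$. So the choice $U=GQ$, $V=GY$ gives an error of at most $a+\frac52\gamma$. These two matrices have norm $n^{O(1)}$. By Lemma~\ref{lem:normalizer} with $p=\tO(1)$, we can compute them to $O(\log n)$ places at cost $\tO(n^\omega)$, adding at most $\gamma/2$ to the error.
\end{proof}

\begin{theorem}\label{th:double}
There is a deterministic doubling routine that uses $\tO(W)$ bit operations.
\end{theorem}

\begin{proof}
We implement Algorithm~\ref{alg:double}. The last two Newton steps and the final normalizers are computed directly, at cost $\tO(W_0)$. For $0\le t<N$ we will construct $\Sigma_t\in\cS^n$ with $O(\log n)$-bit entries and $\err(\Sigma_t,S_t)\le1/20$, together with the exact matrix $\cH(\Sigma_t)$.

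\emph{The Newton steps.} By \eqref{eq:mono}, $0.95^2H(y_t)\preceq\cH(\Sigma_t)\preceq1.05^2H(y_t)$. So $-\cH(\Sigma_t)^{-1}\nabla f_{\eta_t}(y_t)$ differs from the Newton step by at most $(0.95^{-2}-1)/20<0.006$ in the local norm. Computing it to $O(\log n)$ places gives a valid $d_t$. Together with $S_t$ and the gradient, this costs $\tO(mn^2+n^\omega+m^\omega)$ per step, and $\tO(W)$ in total.

\emph{The schedule.} Put $\bar n=\max\{m,n\}$, and let $h^*$ be the largest power of two that is at most $\min\{\sqrt n,\bar n^{\omega-2}\}$. If $h^*$ divides $t$, we compute $\Sigma_t$ with $\err(\Sigma_t,S_t)\le\gamma$, and also $\cH(\Sigma_t)$, from scratch. Otherwise let $h<h^*$ be the largest power of two dividing $t$. We then obtain $\Sigma_t$ by applying Lemma~\ref{lem:lowrank} to $S_t$ and $\Sigma_{t-h}$, with the following parameters.

Suppose that $\err(\Sigma_{t-h},S_{t-h})\le a\le1/20$, where $a$ is a multiple of $\gamma$. The function $\|\ln(S^{-1/2}S'S^{-1/2})\|_F$ is a metric on positive definite matrices \cite[\S6.1]{Bhatia}. Consecutive matrices $S_i$ are at distance at most $1/10$, because
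\[
\|S_i^{-1/2}S_{i+1}S_i^{-1/2}-I\|_F=\|d_i\|_{y_i}\le0.06 .
\]
Hence the ordered eigenvalues $\kappa_j$ of $S_t^{1/2}S_{t-h}^{-1}S_t^{1/2}$ satisfy $\sum_j\ln^2\kappa_j\le h^2/100$. At most $h^2/\gamma^2$ of them have $|\kappa_j-1|>\gamma$, since this implies $|\ln\kappa_j|>\gamma/2$.

The $j$-th eigenvalue of $S_t^{1/2}\Sigma_{t-h}S_t^{1/2}$ lies between $(1-a)\kappa_j$ and $(1+a)\kappa_j$. So Lemma~\ref{lem:lowrank} applies with $\rho=h^2/\gamma^2$ and with $a+2\gamma$ in place of $a$. It yields $\err(\Sigma_t,S_t)\le a+5\gamma$. Each $\Sigma_t$ arises from a fresh matrix by fewer than $\log_2N$ such corrections. By induction, its error is at most $5\gamma\log_2N=1/20$.

\emph{Updating the Hessian.} Write $\Sigma_t-\Sigma_{t-h}=\bar U\bar V^\tp$, where $\bar U$ and $\bar V$ have $2s=\tO(h^2)$ columns. Since $\Tr(\Sigma B_i\Sigma'B_j)=\Tr(\Sigma'B_i\Sigma B_j)$ for symmetric matrices,
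\begin{align*}
\cH(\Sigma_t)_{ij}-\cH(\Sigma_{t-h})_{ij}&=\Tr\bigl((\Sigma_t-\Sigma_{t-h})B_i(\Sigma_t+\Sigma_{t-h})B_j\bigr)\\
&=\Tr\bigl((B_i\bar V)^\tp(\Sigma_t+\Sigma_{t-h})B_j\bar U\bigr).
\end{align*}
Forming all $B_i\bar V$ and all $(\Sigma_t+\Sigma_{t-h})B_j\bar U$ costs $\tO(mn^2s^{\omega-2})$. Their inner products are the entries of a product of an $m\times2ns$ matrix with a $2ns\times m$ matrix. Including Lemma~\ref{lem:lowrank}, the update thus costs
\[
\tO\bigl(n^\omega+n^2h^2+mn^2h^{2\omega-4}+m^\omega+m^{\omega-1}nh^2\bigr).
\]
There are $O(\log n)$ values of $h$, and each occurs at most $N/h$ times. We have $h^{2\omega-5}\le1$, $n^2h\le\bar n^\omega$ and $h\le\sqrt n$. So all updates together cost $\tO(W)$.

Finally, there are $N/h^*=O(1+\sqrt n\,\bar n^{2-\omega})$ fresh computations, each of cost $\tO(W_0)$. Since $W_0\le2mn^2\bar n^{\omega-2}$, their total cost is $\tO(W_0+\sqrt n\,mn^2)=\tO(W)$.
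\end{proof}

\section{Rounding the instance}\label{sec:rounding}

A transformation of gain $2^k$ could be found by calling a doubling routine $k$ times and updating the instance after each call. These updates would cost time quadratic in $k$. Algorithm~\ref{alg:reduce} makes the same number of calls, but each update is applied only to as many bits as are needed at that level of the recursion.

\begin{algorithm}
\caption{$\textsc{Reduce}(P,k)$}\label{alg:reduce}
\begin{algorithmic}
\REQUIRE a power of two $k\ge1$ and an instance $P$ with $\df(P)\le(2+1/k)\delta$
\STATE $\hat P\leftarrow P$ rounded to $p(k)$ places
\IF{$k=1$}
\STATE return the output of a doubling routine on $\hat P$
\ELSE
\STATE $g_1\leftarrow\textsc{Reduce}(\hat P,k/2)$
\STATE $g_2\leftarrow\textsc{Reduce}(\hat Pg_1,k/2)$
\STATE return $g_1g_2$ rounded to $p(k)$ places
\ENDIF
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{th:reduce}
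Let $k$ be a power of two, and let $P$ have $O(k+\log n)$-bit entries and defect at most $(2+1/k)\delta$. Then $\textsc{Reduce}(P,k)$ returns a transformation $g$ of gain $2^k$, with $O(k+\log n)$-bit entries, such that
\[
\df(Pg)\le(2-1/k)\delta .
\]
If the doubling routine costs at most $D$ bit operations, then the total cost is $\tO(k(D+W_0))$. With the routine of Theorem~\ref{th:double} it is $\tO(Wk)$.
\end{theorem}

\begin{proof}
We use induction on $k$ and the inequality $2^{-k}\le1/(2k)$. By Lemma~\ref{lem:perturb}(a),
\[
\df(\hat P)\le(2+2/k)\delta\le 1/64 .
\]

Let $k=1$. The output $g$ is entrywise within $2^{-p(1)}$ of some $g^\circ$ with $\df(\hat Pg^\circ)\le\delta/2$. Apply Lemma~\ref{lem:perturb}(b), regarding $(P,g)$ as a perturbation of $(\hat P,g^\circ)$. This gives $\df(Pg)\le\delta$, as claimed.

Let $k\ge2$. The bound on $\df(\hat P)$ is exactly what the first recursive call requires. Hence $\df(\hat Pg_1)\le(2-2/k)\delta$, and the second call is valid too. So $g^\circ=g_1g_2$ has gain $2^k$ and $\df(\hat Pg^\circ)\le(2-2/k)\delta$. Lemma~\ref{lem:perturb}(b), applied as before, gives
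\[
\df(Pg)\le(2-2/k)\delta+\delta/(2k)\le(2-1/k)\delta .
\]
By Lemma~\ref{lem:bound}, the entries of $g$ have $O(p(k))$ bits.

Apart from its two recursive calls, a call with $k\ge2$ performs two roundings and computes $\hat Pg_1$ and $g_1g_2$. All numbers involved have $O(p(k))$ bits. The constant here does not depend on the depth, since every call rounds its input and its output. The cost $\Phi(k)$ therefore satisfies $\Phi(1)\le D+\tO(W_0)$ and $\Phi(k)\le2\Phi(k/2)+\tO(W_0k)$. This gives $\Phi(k)=\tO(k(D+W_0))$.
\end{proof}

\section{Initialization and exact feasibility}\label{sec:init}

We return to problem \eqref{eq:sdp} with integral data. Let $K=2^l$, where $l$ is a power of two. We require that $K\ge256n$, that $K\ge1/\epsilon$, and that $K$ bounds the absolute values of all entries of the data. The number $l$ is a guess for $\ell$. Put
\[
\mu=K^{-6},\qquad\beta=K^{-14},\qquad\nu=n+2 .
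\]

\subsection*{The auxiliary instance}

We use a standard big-$M$ embedding, applied to data shifted by $\mu I$. The shift leaves room for an exact correction at the end. Let
\[
\bar C=C-\mu I,\qquad\bar b=b-\mu AI,\qquad w=\bar b/K-AI .
\]
Define an instance $P$ with matrices of order $\nu$ and variables $(y,\tau)\in\R^m\times\R$ by
\[
S(y,\tau)=\diag\bigl(\beta\bar C+A^*y,\ 0,\ \delta+w^\tp y\bigr)+(1+\tau)I,\qquad c=\cB^*I .
\]
Passing from $(n,m)$ to $(n+2,m+1)$ changes $W$ only by a constant factor. For $Z\in\cS^\nu$, let $Z_1$ be its leading $n\times n$ block, and let $z',z''$ be its last two diagonal entries. The equation $\cB^*Z=c$ reads
\begin{equation}\label{eq:aux}
AZ_1+z''w=\bar b/K,\qquad\Tr Z_1+z'+z''=\nu .
\end{equation}
Note that $\|B_0-I\|_F\le\delta+\beta\|\bar C\|_F\le2\delta$.

\subsection*{One trial}

A \emph{trial} with parameter $l$ consists of four steps.
\begin{enumerate}
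\item Run the algorithm of Lemma~\ref{lem:normalizer} on $\cB^*\cB$ with $p=8l$. The trial fails unless that algorithm stays within its time and length bounds and returns a matrix $T_0$ with $\|T_0^\tp\cB^*\cB T_0-I\|_F\le\delta$. Put $P_1=P\,(1,0,T_0,I)$. Since $c=\cB^*I$, we have $\df(P_1)\le2\delta$.
\item Compute $g=(K^{32},u,T,G)=\textsc{Reduce}(P_1,32l)$ and $(y,\tau)=T_0u$.
\item Compute $\tilde Z\in\cS^\nu$ with $O(l)$-bit entries and $\|\tilde Z-Z(P_1g)\|_F\le K^{-11}$. Let $\tilde Y$ be $K$ times the leading $n\times n$ block of $K^{-32}G\tilde ZG^\tp$. Compute exactly
\[
\Delta=A^*(AA^*)^{-1}(\bar b-A\tilde Y),\qquad X^*=\tilde Y+\mu I+\Delta,\qquad y^*=-y/\beta .
\]
\item The trial succeeds if $\|\Delta\|_F\le\mu$, $1+\tau\le\beta\mu$ and $\langle C,X^*\rangle-b^\tp y^*\le\epsilon$.
\end{enumerate}

\begin{lemma}\label{lem:trial}
A trial costs $\tO(Wl)$ bit operations. If it succeeds, then $X^*$ and $y^*$ satisfy the conclusion of Theorem~\ref{th:main}.
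\end{lemma}

\begin{proof}
Step 2 costs $\tO(Wl)$ by Theorem~\ref{th:reduce}. Step 1 and the computation of $\tilde Y$ cost $\tO(W_0l)$ by Lemma~\ref{lem:normalizer}.

By Theorem~\ref{th:solve}, the vector $x=(AA^*)^{-1}(\bar b-A\tilde Y)$ also costs $\tO(W_0l)$. By Cramer's rule its entries have a common denominator and numerators of $\tO(ml)$ bits. Cut each numerator into $m$ pieces of $\tO(l)$ bits. Then $A^*x$ is obtained from one product of an $n^2\times m$ matrix with an $m\times m$ matrix, at cost $\tO(W_0l)$. Step 4 costs $\tO(mn^2l)$.

Now suppose the trial succeeds. By construction $AX^*=b$. By \eqref{eq:Z} we have $\tilde Z\succ0$, so $\tilde Y\succeq0$, and the first test gives $X^*\succeq0$. By Lemma~\ref{lem:bound}, $S(y,\tau)\succ0$. Its leading $n\times n$ block $S_1$ satisfies
\begin{equation}\label{eq:slack}
C-A^*y^*=\beta^{-1}S_1+\bigl(\mu-\beta^{-1}(1+\tau)\bigr)I .
\end{equation}
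So the second test gives $C-A^*y^*\succeq0$. The third test is the required bound on the gap.
\end{proof}

\begin{lemma}\label{lem:success}
Under the assumptions of Theorem~\ref{th:main}, every trial with $l\ge\ell$ succeeds.
\end{lemma}

\begin{proof}
Conditions (i) and (ii) hold with $K$ in place of $2^\ell$. In particular $\|\bar C\|_F\le2K$ and $\|w\|\le K^2$, and hence $\|\cB\|\le K^3$.

Suppose that $\|\cB(y,\tau)\|_F\le1$ for some $(y,\tau)$. The middle block shows that $|\tau|\le1$, and then the first block shows that $\|y\|\le K(1+\sqrt n)$. So the singular values of $\cB$ are at least $K^{-2}$, and Lemma~\ref{lem:normalizer} applies in Step 1. The map $\cB T_0$ is within $K^{-5}$ of an isometry, and the test in Step 1 is passed.

Apply Lemma~\ref{lem:bound} to $P_1$ and $g$, and recall that $T_0$ is invertible. For the point $(y,\tau)$ of Step 2, the matrices $S=S(y,\tau)$ and $Z=K^{-32}GZ(P_1g)G^\tp$ are positive definite, $Z$ satisfies \eqref{eq:aux}, and
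\begin{equation}\label{eq:gap}
\langle S,Z\rangle\le2\nu K^{-32}\le\beta\mu .
\end{equation}
Put $Y=KZ_1$. Since $\|G\|^2\le11\nu K^{32}$ and $11\nu\le K$, we have $\|\tilde Y-Y\|_F\le K^{-9}$.

We compare $Z$ with a second solution of \eqref{eq:aux}, namely
\[
Z^0=\diag(Z^0_1,\ \nu-\Tr Z_1^0,\ 0),\qquad Z_1^0=(X_0-\mu I)/K .
\]
It satisfies $Z^0\succeq0$ and $Z_1^0\succeq I/(2K^2)$. As $\cB^*(Z^0-Z)=0$ and $\Tr Z^0=\Tr Z$,
\[
\langle S,Z^0-Z\rangle=\langle B_0,Z^0-Z\rangle=\beta\langle\bar C,Z_1^0-Z_1\rangle-\delta z'' .
\]
With \eqref{eq:gap} and $\|Z_1^0-Z_1\|_F\le2\nu$, this gives
\[
\delta z''+\langle S,Z^0\rangle\le\beta\mu+4\beta K\nu\le\beta K^2 .
\]
Both terms on the left are nonnegative. Therefore
\begin{equation}\label{eq:small}
z''\le\beta K^3,\qquad\Tr S_1\le2\beta K^4 .
\end{equation}

\emph{First test.} By \eqref{eq:aux} and \eqref{eq:small}, $\|\bar b-AY\|=Kz''\|w\|\le K^{-8}$. So $\|\bar b-A\tilde Y\|\le2K^{-8}$ and $\|\Delta\|_F\le2K^{-7}\le\mu$. We also have $\|\tilde Y-Y+\Delta\|_F\le\mu$, which yields
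\begin{equation}\label{eq:sandwich}
Y\preceq X^*\preceq Y+2\mu I .
\end{equation}

\emph{Second test.} Now $X^*\in\cF$, so $\Tr Y\le\Tr X^*\le K$. Thus $\Tr Z_1\le1$, and \eqref{eq:aux} gives $z'\ge\nu-2\ge1$. Since $S$ is block diagonal, \eqref{eq:gap} implies
\[
0<1+\tau\le(1+\tau)z'\le\langle S,Z\rangle\le\beta\mu .
\]

\emph{Third test.} By \eqref{eq:slack}--\eqref{eq:sandwich},
\begin{align*}
\langle C,X^*\rangle-b^\tp y^*=\langle C-A^*y^*,X^*\rangle
&\le\beta^{-1}\bigl(\langle S_1,Y\rangle+2\mu\Tr S_1\bigr)+\mu\Tr X^*\\
&\le\mu K+4\mu K^4+\mu K\le1/K\le\epsilon .\qedhere
\end{align*}
\end{proof}

\section{Summary and conclusion}

The complete method is Algorithm~\ref{alg:main}.

\begin{algorithm}[h!]
\caption{Interior point method with recursive rounding}\label{alg:main}
\begin{algorithmic}
\REQUIRE integral data $(A,b,C)$ and an accuracy $\epsilon$
\STATE let $l$ be the least power of two that meets the requirements of Section~\ref{sec:init}
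\WHILE{the trial with parameter $l$ does not succeed}
\STATE $l\leftarrow2l$
\ENDWHILE
\STATE return the pair $(X^*,y^*)$ of the last trial
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:success}, Algorithm~\ref{alg:main} stops with $l=O(\ell+\log n)$. By Lemma~\ref{lem:trial}, its output is correct and the costs of the trials add up to $\tO(W\ell)$.
\end{proof}

The assumptions of Theorem~\ref{th:old} allow $X_0$ to be singular, so the corollary needs a short additional argument.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $L=\{0\}$, return $X_0$. Otherwise take $Y\in L$ with $\|Y\|_F=r$. Then $\langle X_0+Y,X_0-Y\rangle\ge0$, so $r\le\|X_0\|_F$. Hence every $X\in\cF$ has
\[
\Tr X\le\sqrt n\,(\|X_0\|_F+R)\le2^{O(\sigma)}R/r .
\]

A rational square matrix of bit size at most $\sigma$ has a determinant of bit size $O(\sigma)$ \cite[Theorem 3.2]{Schrijver}. If the matrix is nonsingular, Cramer's rule then shows that its singular values are at least $2^{-O(\sigma)}$. Applied to a nonsingular $m\times m$ submatrix of the $n^2\times m$ matrix of $A^*$, this gives $\|A^*y\|_F\ge2^{-O(\sigma)}\|y\|$. Applied to a largest nonsingular principal submatrix of $X_0$, it shows by interlacing that the nonzero eigenvalues of $X_0$ are at least $2^{-O(\sigma)}$.

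Multiply $A$, $b$ and $C$ by the product of all their denominators, which is at most $2^\sigma$. This leaves $\cF$ unchanged and only tightens the accuracy requirement. If $X_0\succ0$, then Theorem~\ref{th:main} applies with $\ell=O(\sigma+\log(R/r)+\log(1/\epsilon))$.

Suppose that $X_0v=0$ for some $v\ne0$. For $Y\in L$ with $\|Y\|_F\le r$, both $X_0\pm Y$ are positive semidefinite. This forces $v^\tp Yv=0$ and then $Yv=0$. So every matrix in $L$ vanishes on $\ker X_0$, and the codimension $m$ of $L$ is at least $n$. Thus $X_0$ has to be examined only when $m\ge n$, and in that case $n^3\le W$.

Clear the denominators of $X_0$ row by row and run fraction-free Gauss--Jordan elimination, at cost $\tO(n^3\sigma)$. If $X_0$ is singular, we obtain an integer matrix $V$ whose columns form a basis of $\ker X_0$. Its entries have $O(\sigma)$ bits, and some of its rows form a nonzero multiple of the identity matrix, so $V^\tp V\succeq I$.

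Replace $b$ by $b+A(VV^\tp)$. The matrices in $X_0+L$ vanish on the range of $V$, so the new feasible set is $\cF+VV^\tp$. It contains $X_0+VV^\tp\succeq2^{-O(\sigma)}I$. Theorem~\ref{th:main} applies with $\ell$ of the same order as before, and we subtract $VV^\tp$ from its output.
\end{proof}

Fast matrix multiplication affects only the dependence on the dimensions. With the classical matrix product, and without Section~\ref{sec:hessian}, the same proof gives $\tO(\sqrt n(mn^3+m^2n^2)\ell)$ bit operations. Theorem~\ref{th:reduce} also accepts any doubling routine, and such a routine only ever sees well-conditioned data with $O(\log n)$ bits. It would be interesting to know whether the methods of \cite{HJSTZ,SZ} yield faster doubling routines in their ranges of $m$.

\end{document}
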